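\documentclass{article}
\usepackage{amsmath,amssymb}
\usepackage{fullpage}
\newtheorem{thm}{Theorem}
\newtheorem{lmma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newenvironment{prf}{\noindent\textsl{Proof\\}}{\hfill\rule{1ex}{1.5ex}\vskip2ex}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GL}{\mathrm{GL}}
\begin{document}
\title{Stable Nonrationality in Generic Four-Parameter Families\\ of Cubic Threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{section}{-1}

\begin{abstract}
There is a dense Zariski open set of four-dimensional linear systems of complex cubic threefolds whose very general member is not stably rational. In particular this holds for almost all such systems defined over $\Q$. The same is true for a generic projective translate of any family of dimension at least four. We show that the primitive part of $\Lambda^3H^3$ has no first cohomology on any variety \'etale over the family. A curve of odd class in the intermediate Jacobian would then force a quadratic form to have a nonzero third difference on eight vanishing cycles.
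\end{abstract}

\section{Introduction and History}

We work over $\C$. \emph{Generic} means in a dense Zariski open set, and \emph{very general} means outside a countable union of proper closed subsets. Let $P=\PP^{34}$ be the space of cubic threefolds. The group $\GL_{35}$ acts on $P$, moving families of cubics without preserving their moduli. We prove the following.

\begin{thm}\label{main}
Let $Z\subset P$ be an irreducible closed subvariety of dimension at least $4$. For generic $g\in\GL_{35}$, the very general member of $gZ$ has no decomposition of the diagonal. It is therefore neither stably rational nor retract rational.
\end{thm}

The condition on $g$ is Zariski open, so it can be met over $\Q$. Taking $Z$ linear gives:

\begin{cor}\label{overQ}
There is a nonzero integer polynomial $\Phi$ in the coefficients of five cubic forms with the following property. If $F_0,\dots,F_4\in\Q[x_0,\dots,x_4]$ are cubic forms with $\Phi(F_0,\dots,F_4)\ne0$, and $t_1,\dots,t_4\in\C$ are algebraically independent, then
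$$F_0+t_1F_1+t_2F_2+t_3F_3+t_4F_4=0$$
is a smooth cubic threefold which is not stably rational over $\C$.
\end{cor}

Clemens and Griffiths \cite{CG} proved that no smooth cubic threefold $X$ is rational. Gwena \cite{Gw} reproved this for generic $X$ by degenerating to the Segre cubic, whose ten nodes give a unimodular system that is not cographic. Recently Gong and Xu \cite{GX} showed that $X\times\PP^1$ is never rational.

Stable rationality depends on the cubic. Voisin \cite{V2} proved that $X$ has a decomposition of the diagonal if and only if the minimal curve class on its intermediate Jacobian $JX$ is algebraic. She also found families with at least seven moduli on which this happens, so $g$ cannot be omitted from Theorem \ref{main}. Tschinkel and Zhang \cite{TZ} constructed smooth cubics that are stably rational.

The closest earlier work is that of Engel, de Gaay Fortman and Schreieder \cite{EFS}. They proved that a very general cubic threefold has no decomposition of the diagonal; see also \cite{V3}. Their criterion needs a degeneration in which the vanishing cycles of a non-cographic unimodular system are controlled by independent parameters. This takes at least nine parameters, and they use Gwena's degeneration. Their result gives Theorem \ref{main} for very general $g$. It does not decide the question for any four-dimensional family defined over a number field.

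A generic four-dimensional family contains no cubic with that many nodes, and our proof does not use \cite{EFS}. Its main step is Theorem \ref{vanish}, a vanishing theorem valid after an arbitrary generically finite base change, in the spirit of Nori \cite{No} and Hain \cite{Ha}. This makes the Johnson class \cite{Jo} of any curve in $JX$ trivial modulo translations. The resulting parity obstruction is related to the half-integrality found by Morita \cite{Mo}. As in \cite{EFS}, we compare the vanishing cycles of the curve with those of $X$. We do not decide whether Theorem \ref{main} holds with fewer parameters, or whether some cubic over a number field is not stably rational over $\C$.

Section \ref{tools} collects general results on monodromy, and Section \ref{lattices} contains the linear algebra. Section \ref{cubics} describes mildly singular cubics through curves of genus four. Section \ref{proof} proves the vanishing theorem and then Theorem \ref{main}.

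\section{Monodromy results}\label{tools}

Coefficients are in $\Q$ unless indicated. For a symplectic space $V$ with bivector $\theta\in\Lambda^2V$, put
$$R(V)=\Lambda^2V/\Q\theta,\qquad T(V)=\Lambda^3V/\theta\wedge V.$$
If $\dim V\ge6$, these are nontrivial absolutely irreducible representations of $\Sp(V)$.

\subsection{Sheaves on projective space}

Say that a constructible complex $\cF$ has \emph{depth} $d$ if it has no cohomology sheaves in negative degrees and $\cF[d]\in{}^pD^{\ge0}$. We use the following facts from \cite[\S4]{BBD}. The constant sheaf on a smooth $d$-fold has depth $d$. Depth is preserved by $Rh_*$ for quasi-finite $h$, adds under external products, and grows by the relative dimension under smooth pullback. On an affine variety, depth $d$ implies $H^i_c(\cF)=0$ for $i<d$.

Consider a sheaf on a smooth $d$-fold, constructible for a Whitney stratification whose strata have codimension at most $2$. It has depth $d$ if no local section is supported in positive codimension and local sections extend across the strata of codimension $2$.

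The next lemma is proved by Deligne's join construction, as in \cite{FL}.

\begin{lmma}\label{barth}
Let $\cF$ and $\cG$ be complexes on $\PP^n$ of depths $2$ and $n$. If $H^0(\cG)=H^1(\cG)=0$, then $H^1(\cF\otimes\cG)=0$.
\end{lmma}

\begin{prf}
Let $u:W\to\PP^{2n+1}$ be the inclusion of $\{[v:w]\mid v,w\ne0\}$, a $\C^*$-bundle over $\PP^n\times\PP^n$. Let $\mathcal E$ be the pullback of $\cF\boxtimes\cG$ to $W$. Then $Ru_*\mathcal E$ has depth $n+3$, and $H^1(Ru_*\mathcal E)=0$ by the K\"unneth formula and the Gysin sequence. Its restriction to $\{v=w\}\cong\PP^n$ is $\cF\otimes\cG$. The complement $O$ of this subspace is a union of $n+1$ affine open sets, so $H^i_c(O,Ru_*\mathcal E)=0$ for $i<3$. Hence restriction to $\{v=w\}$ is surjective on $H^1$.
\end{prf}

\subsection{Short local systems and links}\label{links}

When studying monodromy over a variety $\Sigma$, we freely replace $\Sigma$ by a smooth dense open subset of a finite cover.

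\begin{defn}
A local system on $\Sigma$ is \emph{short} if each of its composition factors is trivial or is a summand of a polarizable variation of Hodge structure of type $(1,0),(0,1)$.
\end{defn}

A polarizable variation is semisimple. Each irreducible complex summand carries a variation, unique up to a shift of indices, and the isotypic decomposition is compatible with these variations \cite[1.12--1.13]{De}. So if $M$ is a weight one variation of rank at least $6$ with monodromy Zariski dense in $\Sp(M)$, then \emph{$R(M)$ is not short}: it has three nonzero Hodge numbers.

Let $Y$ be a normal variety and $Y^\circ$ a smooth dense open subset. Choose an algebraic Whitney stratification of the pair, and a stratum $\Sigma\subset Y\setminus Y^\circ$ of codimension $1$ or $2$. The part in $Y^\circ$ of a tubular neighborhood of $\Sigma$ fibers over $\Sigma$. Write $\Gamma$ for its fundamental group and $L$ for that of the fiber, so that $L\to\Gamma\to\pi_1(\Sigma)\to1$ is exact. The restriction to $L$ of a cohomology class on $Y^\circ$ is $\Gamma$-invariant. A $\Gamma$-module is called short if its composition factors are short local systems on $\Sigma$.

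In codimension $1$, the group $L$ is generated by a meridian. In codimension $2$, take a log resolution of $Y$ which blows up $\Sigma$. Up to homotopy, the fiber is then a union of circle bundles over punctured exceptional curves $E^\circ$, glued along tori. These curves form smooth families over $\Sigma$. Let $\mu_E$ denote the meridian of $E$. The Mayer--Vietoris and Leray sequences give:

\begin{lmma}\label{link}
Let $\Sigma$ have codimension $2$, and let $V$ be a $\Gamma$-module. Each composition factor of $H^1(L,V)$ either has rank at most $\dim V$ or occurs in some $H^1(E^\circ,V^{\mu_E})$. The module $H_1(L,\Q)$ is short.
\end{lmma}

\subsection{Special subvarieties}\label{special}

A nonisotrivial family of principally polarized abelian varieties of dimension $n$ either has monodromy Zariski dense in $\Sp_{2n}$ or maps into a proper special subvariety of $\cA_n$ \cite{An}. By the classification of Hodge groups in \cite{MZ}, proper special subvarieties have dimension at most $4$ in $\cA_3$ and at most $7$ in $\cA_4$.

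Let $W$ be an irreducible subvariety of a Shimura variety, and $\langle W\rangle$ the smallest weakly special subvariety containing it. The \emph{defect} of $W$ is $\dim\langle W\rangle-\dim W$. It is \emph{weakly optimal} in $V$ if every strictly larger irreducible closed subvariety of $V$ has larger defect. We need the following consequence of the Ax--Schanuel theorem.

\begin{lmma}[\cite{DR}, \cite{MPT}; see also \cite{Ga}]\label{finite}
Given $V$, there are finitely many pairs $(\mathcal S,N)$, with $\mathcal S$ special and $N$ a connected semisimple normal subgroup of the group defining $\mathcal S$, such that for every weakly optimal $W\subset V$ the variety $\langle W\rangle$ is the image in $\mathcal S$ of an $N(\mathbb R)^+$-orbit for one of these pairs.
\end{lmma}

\section{Symplectic lattices}\label{lattices}

Let $V$ be symplectic of dimension at least $8$. Write $\iota_x$ for contraction with $\langle x,\cdot\rangle$. For $\delta\ne0$, the logarithm of the transvection in $\delta$ acts on exterior powers as $N_\delta=\delta\wedge\iota_\delta$. Put $V_\delta=\delta^\perp/\delta$. For an orthogonal decomposition $V=V_0\oplus V'$ with $\dim V_0=2$, we have
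\begin{equation}\label{split}
T(V)\cong\Lambda^3V'\oplus\bigl(V_0\otimes R(V')\bigr),\qquad R(V)\cong\Lambda^2V'\oplus(V_0\otimes V').
\end{equation}
This gives the following statements about modules over the stabilizer of $\delta$.
\begin{itemize}
\item[(a)] $N_\delta T(V)\cong R(V_\delta)$. Neither $T(V)/N_\delta T(V)$ nor $R(V)/\delta\wedge V$ has a trivial composition factor.
\item[(b)] $R(V_\delta)$ is a composition factor of $R(V)$. Every nonzero submodule of $R(V)$ contains $N_\delta R(V)\cong V_\delta$.
\end{itemize}
The last assertion holds because, in an irreducible representation, the vectors fixed by the unipotent radical of a parabolic subgroup form an irreducible module over the Levi factor.

Now let $H_\Z$ be a lattice with symplectic basis $a_1,\dots,a_5,b_1,\dots,b_5$, also written $e_1,\dots,e_{10}$. Put $H=H_\Z\otimes\Q$ and $R_\Z=\Lambda^2H_\Z/\Z\theta$. Define
$$Q:H_\Z\to R_\Z/2R_\Z,\qquad Q\Bigl(\sum x_ie_i\Bigr)=\sum_{i<j}x_ix_j\,e_i\wedge e_j.$$
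Then $Q(x+y)=Q(x)+Q(y)+x\wedge y$.

\begin{lmma}\label{cube}
For $I\subset\{1,2,3\}$ put $\delta_I=a_4+\sum_{i\in I}a_i$. No linear map $\ell:H\to R(H)$ satisfies
$$\ell(\delta_I)\equiv\tfrac12Q(\delta_I)\pmod{R_\Z+\delta_I\wedge H}\qquad\text{for all }I.$$
\end{lmma}

\begin{prf}
Let $\varphi(x)$ be the coefficient of $a_1\wedge a_2\wedge a_3$ in $x\wedge\ell(x)$. It is well defined because this monomial does not occur in $\theta\wedge H$. As $\varphi$ is a quadratic form, $\sum_I(-1)^{|I|}\varphi(\delta_I)=0$. But the congruences give $\varphi(\delta_I)\in\frac12+\Z$ for $I=\{1,2,3\}$, and $\varphi(\delta_I)\in\Z$ for the other seven sets.
\end{prf}

Let $C$ be a closed oriented surface of genus at least $3$ with a base point, and $\theta_C$ its bivector. Let $p:H_1(C)\to V$ be a linear map to a symplectic space with $\Lambda^2p(\theta_C)\in\Q\theta$.

\begin{defn}
An \emph{area function} for $p$ is a map $w:\pi_1(C)\to R(V)$ such that
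$$w(\alpha\beta)=w(\alpha)+w(\beta)+\tfrac12\,p\alpha\wedge p\beta.$$
\end{defn}

Equivalently, $(p,w)$ is a homomorphism to $V\times R(V)$ with the corresponding group law. The values of $w$ on the standard generators can be chosen freely, because the surface relation maps to $\Lambda^2p(\theta_C)=0$ in $R(V)$. So the area functions form an affine space over $\mathrm{Hom}(H_1(C),R(V))$. They satisfy
\begin{equation}\label{conj}
w(\beta\alpha\beta^{-1})=w(\alpha)+p\beta\wedge p\alpha.
\end{equation}
When $p$ is the identity, pointed mapping classes act by $(\gamma w)(\alpha)=\gamma\bigl(w(\gamma^{-1}\alpha)\bigr)$.

\begin{lmma}[\cite{Jo}, \cite{Mo}]\label{johnson}
There are an area function $w_C$ for the identity and a cocycle $\tau$ on the pointed mapping class group, with values in $\Lambda^3H_1(C)$, such that $(\gamma w_C-w_C)(\alpha)=\iota_\alpha\tau(\gamma)$.
\end{lmma}

\begin{prf}
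By Johnson's theorem, the Torelli group acts by translations in the subspace $\Lambda^3H_1(C)$, embedded by contraction. Hence the integral symplectic group acts on the quotient of the affine space by this subspace. Its central element $-1$ has linear part $-1$ and so has a unique fixed point. The whole group fixes that point. Take $w_C$ above it.
\end{prf}

\section{Cubic Threefolds and Curves of Genus Four}\label{cubics}

\subsection{Nodes and cusps}

Let $\Delta\subset P$ be the discriminant and $U$ its complement. Let $H_\Z$ be the local system $H^3(X,\Z)=H_1(JX,\Z)$ on $U$, and put $T=T(H)$. The minimal curve class is $\theta\in\Lambda^2H_\Z=H_2(JX,\Z)$.

By \cite{Be}, the monodromy group is the full stabilizer in $\Sp(H_\Z)$ of a quadratic refinement $\kappa$ of the intersection form modulo $2$, and $\kappa=1$ on vanishing cycles. This stabilizer is transitive on primitive vectors with $\kappa=1$. Choose the symplectic basis so that $\kappa(a_1)=\kappa(a_2)=\kappa(a_3)=0$ and $\kappa(a_4)=1$. Then \emph{all eight vectors $\delta_I$ are vanishing cycles}.

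Let $\Delta_1$, $\Delta_{11}$ and $\Delta_2$ be the loci of cubics whose singularities are exactly one node, two nodes, and one cusp (an $A_2$ point). They are irreducible, of codimensions $1$, $2$ and $2$. Let $\Delta_{12}$ be a component of the codimension $3$ locus of cubics with exactly one node and one cusp. Along these strata $P$ is simultaneously versal for the singularities. The complement of
$$P'=U\cup\Delta_1\cup\Delta_{11}\cup\Delta_2$$
has codimension $3$.

We recall the projection from a singular point; see \cite{CG} and \cite{CL}. Write $X=\{x_0f_2+f_3=0\}$, and let $C_X=\{f_2=f_3=0\}\subset\PP^3$. The point is a node if $f_2$ has rank $4$. It is a cusp if $f_2$ has rank $3$ and $C_X$ misses the vertex. In both cases the other singularities of $X$ correspond to those of $C_X$, with the same types, and the canonical curve $C_X$ determines $X$ up to projective equivalence.

Put $H'=H^1(C_X)$, of rank $8$ on $\Delta_1$ and $\Delta_2$. Near $\Delta_1$ we have $H'=H_\delta$, where $\delta$ is the vanishing cycle. Near $\Delta_2$ we have $H=V\oplus H'$, where $V$ is the plane spanned by the vanishing cycles. Along $\Delta_{11}$ and $\Delta_{12}$ (projecting from the cusp), $C_X$ is irreducible with one node. We write $M$ for $H^1$ of its normalization, of rank $6$.

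\begin{lmma}\label{mono}
The identity components of the Zariski closures of the monodromy groups are as follows.
\begin{itemize}
\item[(i)] For $H'$ on $\Delta_1$ or on $\Delta_2$, it is $\Sp(H')$.
\item[(ii)] For $H'$ on the part of $\Delta_2$ near $\Delta_{12}$, it is the stabilizer of the vanishing cycle of the node.
\item[(iii)] For $H$ near $\Delta_{11}$, it is the pointwise stabilizer of the two vanishing cycles $\delta_1,\delta_2$.
\end{itemize}
\end{lmma}

\begin{prf}
On a stratum of codimension $c$, the curve $C_X$ has at least $10-c$ moduli. So (i) follows from \S\ref{special}.

On $\Delta_{12}$, the normalization with its two marked points $r,s$ has at least $7$ moduli. Without the points it has at least $5$, so the monodromy on $M$ is Zariski dense. Since $7>\dim\mathcal M_3$, there is a curve along which the normalization is constant and the point $r-s$ of its Jacobian moves. A nonconstant map from a curve to an abelian variety is nonzero on $H_1$. So the monodromy along this curve is trivial on $M$, but nontrivial on its extension $H^1(C_X)$. As $M$ is irreducible, the Zariski closure contains the whole unipotent radical of the stabilizer. This proves (ii).

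The same argument applies to $H_{\delta_1}$ and $H_{\delta_2}$ near $\Delta_{11}$. Modulo its center, the unipotent radical of the pointwise stabilizer is $M\delta_1\oplus M\delta_2$. Our group meets it in a submodule projecting onto each summand. Near a point where the first node becomes a cusp, a loop following the discriminant around the cusp acts as $-1$ on $V$ and as $1$ on $V^\perp$. The submodule is therefore stable under $(-1,1)$, and so is everything. Commutators give the center.
\end{prf}

\subsection{The universal family}

Let $j:U\to P'$ be the inclusion, and put $\cH=j_*H$ and $\cT=j_*T$.

\begin{lmma}\label{ambient}
$H^0(P',\cT)=H^1(P',\cT)=0$.
\end{lmma}

\begin{prf}
The system $T$ has no invariants and is a summand of $\Lambda^3H$. So we must show that any $\eta\in H^1(P',j_*\Lambda^3H)$ is zero. It suffices to do this on a generic plane $\Pi\subset P'$, since $\pi_1(\Pi\cap U)\to\pi_1(U)$ is onto.

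Let $\pi:\mathcal X\to\Pi$ be the family of cubics. In each fiber the vanishing cycles are independent, so the cone of the map $\bigoplus_{i=0}^3\Q[-2i]\to R\pi_*\Q$ given by the hyperplane class is $\cH[-3]$. The Lefschetz theorem for the ample divisor $\mathcal X\subset\Pi\times\PP^4$ gives $H^0(\Pi,\cH)=H^1(\Pi,\cH)=0$.

Both $\cH$ and $\Lambda^2\cH$ have depth $2$ on $\Pi$. For the latter, this follows from $\bigcap\Lambda^2(\delta^\perp)=\Lambda^2(\bigcap\delta^\perp)$, where $\delta$ runs over the local vanishing cycles. By Lemma \ref{barth}, $H^1(\Pi,\Lambda^2\cH\otimes\cH)=0$, and hence $H^1(\Pi,\Lambda^3\cH)=0$.

Let $\mathcal Q=j_*\Lambda^3H/\Lambda^3\cH$. Along $\Delta_1$, the map $x\mapsto\theta\wedge x$ identifies $H'$ with $\mathcal Q$. At a cusp, the stalk of $\mathcal Q$ is $\Lambda^2V\otimes H'$. At a point of $\Delta_{11}$, write $H=V_1\oplus V_2\oplus M$ with symplectic planes $V_i\ni\delta_i$. The stalk there is
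$$\Lambda^2V_1\otimes(M\oplus\Q\delta_2)\ \oplus\ \Lambda^2V_2\otimes(M\oplus\Q\delta_1).$$
Thus $\mathcal Q$ is the ordinary direct image of $H'$ from $\Delta_1$, and we get injections
$$H^1(\Pi,j_*\Lambda^3H)\hookrightarrow H^1(\Pi,\mathcal Q)\hookrightarrow H^1(\Pi\cap\Delta_1,H').$$
It remains to show that the image $\eta'\in H^1(\Delta_1,H')$ of $\eta$ vanishes. By construction, $\eta'$ is locally trivial near $\Delta_{11}$ and $\Delta_2$.

The position of the node fibers $\Delta_1$ over $\PP^4$, so we may fix the node and work on the space $\C^{30}$ of pairs $(f_2,f_3)$. Let $W\subset\C^{30}$ be the preimage of $P'$, whose complement has codimension at least $2$. Let $\rho:\mathcal C\to W$ be the family of curves $C_X$. Local triviality means that $\eta'$ comes from $H^1(W,R^1\rho_*\Q)$.

Now $\mathcal C$ is the complement of a subset of codimension at least $2$ in a vector bundle over $\PP^3$. So $H^2(\mathcal C)$ is spanned by the hyperplane class, and injects into $H^0(R^2\rho_*\Q)$. The hyperplane class also shows that $H^3(W)\to H^3(\mathcal C)$ is injective. The Leray spectral sequence gives $H^1(W,R^1\rho_*\Q)=0$.
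\end{prf}

\subsection{Families in general position}

\begin{lmma}\label{generic}
Let $Z\subset P$ be irreducible and closed of dimension $4$. For generic $g$ the following hold.
\begin{itemize}
\item[(i)] $\dim(gZ\setminus P')\le1$. If $W$ is one of $U,\Delta_1,\Delta_{11},\Delta_2,\Delta_{12}$, then $gZ\cap W$ is irreducible of the expected dimension. The intersection $gZ_{\rm sm}\cap W$ is transversal, and its fundamental group maps onto $\pi_1(W)$.
\item[(ii)] On every irreducible surface in $gZ\cap\Delta_1$, the monodromy of $H'$ is Zariski dense in $\Sp(H')$.
\end{itemize}
\end{lmma}

\begin{prf}
For (i), use Kleiman's transversality theorem and apply the Bertini theorem \cite[Theorem 1.1]{FL} to $\{[v:w]\mid[v]\in Z_{\rm sm},\,[w]\in W\}\subset\PP^{69}$. This smooth variety has dimension at least $36$, so its generic linear section of codimension $35$ is irreducible and surjects on $\pi_1$. Such a section is given by $w=gv$.

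For (ii), the period map $\Delta_1\to\cA_4$ has constant rank $9$, by the local Torelli theorem for nonhyperelliptic curves. The tangent directions it kills form a subvariety of dimension $56$ in the $67$-dimensional homogeneous space of tangent directions to $P$. The tangent directions to a smooth stratum of $Z$ form a variety of dimension at most $7$. Hence, for generic $g$, the period map is quasi-finite on $gZ\cap\Delta_1$.

Regard $\GL_{35}$ as an open subset of $\cA_1^k$, where $k=35^2$ and $\cA_1$ is the $j$-line. Let $\mathcal V\subset\cA_4\times\cA_1^k$ be the closure of the set of pairs $(JC_X,g)$ with $X\in gZ\cap\Delta_1$. Its fiber over a generic $g$ has dimension $3$.

Suppose that for such a $g$ a surface $\Sigma$ violates (ii). By \S\ref{special}, the closure of its image in $\mathcal V$ has defect at most $7-2=5$. Enlarge it to a maximal irreducible closed subvariety $W\subset\mathcal V$ of defect at most $5$. Then $W$ is weakly optimal. Let $(\mathcal S,N)$ be the pair given by Lemma \ref{finite}.

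The projection of $N$ to $\Sp_8$ is nontrivial, because $JC_X$ varies on $\Sigma$. If it were onto, Goursat's lemma would give $\langle W\rangle=\cA_4\times A$ for some $A\subset\cA_1^k$. As $\dim W\le\dim A+3$, the defect would then be at least $7$. So the projection of $N$ is not normal in $\Sp_8$, and $\mathcal S$ projects into a proper special subvariety of $\cA_4$.

Thus $\Sigma$ maps into one of finitely many subvarieties of $\cA_4$, each of dimension at most $7$ and independent of $g$. Their preimages have codimension at least $2$ in $\Delta_1$. For generic $g$ they meet $gZ$ in dimension at most $1$, which is a contradiction.
\end{prf}

\section{Proof of the Main Theorem}\label{proof}

Fix $Z$ and $g$ as in Lemma \ref{generic}. The main step is the following.

\begin{thm}\label{vanish}
For every variety $Y^\circ$ \'etale over $gZ_{\rm sm}\cap U$, we have $H^1(Y^\circ,T)=0$.
\end{thm}

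Before the proof we need a lemma on elliptic surfaces, to be used at the cusps. Let $Y(3)\subset X(3)$ be the modular curve of level $3$ and its compactification.

\begin{lmma}\label{elliptic}
Let $\Sigma\to gZ\cap\Delta_2$ be dominant and generically finite. Consider a smooth family of punctured curves $B$ over $\Sigma$, with a morphism from its total space to $Y(3)$. Let $V$ be the pullback of the standard local system of rank $2$. Then $R(H')$ is not a composition factor of the local system $H^1(B,V)$ on $\Sigma$.
\end{lmma}

\begin{prf}
Suppose it is. The parabolic part of $H^1(B,V)$ is semisimple, being a subquotient of $H^2$ of a smooth projective family of elliptic surfaces. The other composition factors come from the punctures and have rank at most $2$. So $R(H')\subset H^1(B,V)$.

Partially compactify $\Sigma$ by a divisor $\Sigma_1$ dominating the curve $gZ\cap\Delta_{12}$. After a finite base change, and after adding punctures if necessary, the family extends over the generic point of $\Sigma_1$ as a family of stable pointed maps to $X(3)$. Let $\Gamma_1$ be the fundamental group of the punctured neighborhood of $\Sigma_1$, and let $\mu$ be its meridian. We may assume that $\Gamma_1$ fixes the components and the branches at the nodes. By Lemma \ref{mono}(ii) and (b), every nonzero $\Gamma_1$-submodule of $R(H')$ contains
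$$M_0=(\mu-1)R(H')\cong M,$$
which is irreducible of rank $6$.

Cut a nearby fiber along vanishing circles as $B=B'\cup B''$. Here $B'$ corresponds to the components contracted to points of $X(3)\setminus Y(3)$, and $B''$ to the others.

The pieces of $B'$ map to small punctured discs around those points, so on $B'$ the system $V$ is an extension of trivial systems. Hence $H^1(B',V)$ is short over $\Sigma_1$. By (b), $R(H')$ has the factor $R(M)$ and is not short. Therefore $R(H')\to H^1(B',V)$ has a nonzero kernel, which contains $M_0$.

Cut $B''$ along its remaining vanishing circles into pieces $B_v$. The system $V$ extends over the corresponding punctured components of the special fiber, so $\mu$ acts trivially on $H^1(B_v,V)$. Thus $M_0$ maps to zero there too.

By Mayer--Vietoris, $M_0$ is a subquotient of the sum of the modules $H^0(z,V)$ over the circles $z$ along which we have cut. Each has rank at most $2$, a contradiction.
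\end{prf}

\begin{prf}
[of Theorem \ref{vanish}]

Shrinking $Y^\circ$ and passing to a finite \'etale cover are injective on $H^1$. So assume that $Y^\circ$ is connected and finite \'etale over an open subset of $gZ$, and that $H_\Z/3$ is trivial on it. Let $f:Y\to gZ$ be the normalization in its function field, and let $\xi\in H^1(Y^\circ,T)$. Stratify $Y$ compatibly with the strata of $P$.

Let $\Sigma$ be a stratum of codimension at most $2$ lying over $\Delta$. By Lemma \ref{generic}, it lies over $\Delta_1$, $\Delta_{11}$ or $\Delta_2$. Use the notation $L,\Gamma$ of \S\ref{links}. We claim that at a generic point $y\in\Sigma$:

\begin{quote}
$(*)$ The class $\xi|_L$ is represented by a homomorphism $L\to\cT_{f(y)}$ which kills the meridians of all local divisors lying over $\Delta$.
\end{quote}

\emph{Codimension one.} Here $H^1(L,T)=T/N_\delta T$. It has no $\Gamma$-invariants, by (a) and Lemma \ref{mono}(i). So $\xi|_L=0$.

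\emph{A cusp.} By (\ref{split}), $T=\Lambda^3H'\oplus\bigl(V\otimes R(H')\bigr)$, and the first summand is $\cT_{f(y)}$. Suppose that the second component of $\xi|_L$ is nonzero. Since it is invariant and $R(H')$ is self-dual, $R(H')$ embeds in $H^1(L,V)$. By Lemma \ref{link}, it then occurs in some $H^1(E^\circ,V^{\mu_E})$.

Because of the level structure, $\mu_E$ is unipotent. If it acts nontrivially, $V^{\mu_E}$ is trivial of rank one. Then $H^1(E^\circ,V^{\mu_E})$ is short, whereas $R(H')$ is not. If it acts trivially, the variation $H$ extends over the total space of the curves $E^\circ$. There $V$ is a subvariation, being orthogonal to the isotypic component $H'$. Its lattice is unimodular and has a level $3$ structure, so it is pulled back from $Y(3)$. This contradicts Lemma \ref{elliptic}.

So $\xi|_L$ is represented by a homomorphism to $\Lambda^3H'$. By the codimension one case, its value on a meridian over $\Delta$ lies in $N_\delta T\cap\Lambda^3H'=0$.

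\emph{One or two nodes, in codimension two.} Let $N_i=N_{\delta_i}$ correspond to the local branches of $\Delta$. We may assume that $\Gamma$ fixes the $\delta_i$ and the conjugacy classes of the meridians. A cocycle for $\xi$ makes $\Gamma$ act affinely on $T$. The image of $L$ is unipotent. Let $\mathfrak l$ be the Lie algebra of its Zariski closure. Write its elements as pairs $(u,N)$, meaning $v\mapsto u+Nv$, and let $T_1\subset\mathfrak l$ be the $\Gamma$-submodule of translations.

Each local divisor $b$ over the $i$th branch gives an element $n_b=(u_b,N_i)\in\mathfrak l$, a multiple of the logarithm of its meridian. By the codimension one case, $u_b\in N_iT$. These elements span $\mathfrak l/T_1$. Thus
$$\textstyle\sum N_iT_1\subset[\mathfrak l,\mathfrak l]\subset\sum N_iT_1+N_1N_2T,$$
where $N_1N_2T\cong M$ is present only when there are two nodes. The module $\mathfrak l/[\mathfrak l,\mathfrak l]$ is a quotient of $H_1(L,\Q)$, so it is short by Lemma \ref{link}. Hence $T_1/\sum N_iT_1$ is short. The $N_i$ are nilpotent and commute with $\Gamma$, so $T_1$ is short.

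We show that $N_iT_1=0$. With one node, $N_1T\cong R(H')$ is irreducible and not short, by Lemma \ref{generic}(ii), and the assertion follows.

With two nodes, suppose that $N_1T_1\ne0$. By Lemma \ref{mono}(iii), (a) and (b), there is $t\in T_1$ with $N_1t=\delta_1\wedge\delta_2\wedge m$ and $0\ne m\in M$. For $a$ orthogonal to $\delta_1$ and $\delta_2$, the operator $D_a=a\wedge\iota_{\delta_1}+\delta_1\wedge\iota_a$ lies in the Lie algebra of the monodromy group, so $D_at\in T_1$. In $\Lambda^4H/(\theta\wedge\delta_1\wedge H)$ we have
$$\delta_1\wedge D_at=-a\wedge N_1t=\delta_1\wedge\delta_2\wedge m\wedge a.$$
These elements generate a submodule isomorphic to $R(M)$. It lies in the short module $\delta_1\wedge T_1$, a contradiction. The same argument applies to $N_2$.

Therefore $T_1\subset\cT_{f(y)}$, and $T_1$ is central in $\mathfrak l$. The bracket of lifts of $N_1$ and $N_2$ is then a $\Gamma$-invariant element of $N_1N_2T\cong M$, hence zero. So $\mathfrak l$ is abelian and $\Gamma$ fixes every $n_b$. If $b,b'$ lie over the same branch, then $u_b-u_{b'}\in(N_iT)^\Gamma$, which vanishes by (a) and (b). Write $u_i$ for the common value.

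There is $u\in T$ with $u_i=N_iu$ for all $i$. For one node this is clear. For two nodes, choose $u'$ with $N_1u'=u_1$. Since $N_1u_2=N_2u_1$,
$$u_2-N_2u'\in N_2T\cap\ker N_1=N_2(\ker N_1),$$
where the equality holds because $N_1$ and $N_2$ belong to commuting copies of $\mathfrak{sl}_2$. So $u'$ can be corrected to the required $u$. Moving the origin to $-u$ turns $n_b$ into $(0,N_i)$. The cocycle on $L$ becomes a homomorphism to $T_1$ killing the meridians. This proves $(*)$.

\emph{The global step.} Let $S\subset Y$ be the preimage of a generic linear subspace of codimension $2$. It is a normal surface, transversal to the strata, with $f(S)\subset P'$. Put $S^\circ=S\cap Y^\circ$. Since $\pi_1(S^\circ)\to\pi_1(Y^\circ)$ is onto, it suffices to show that $\xi|_{S^\circ}=0$.

Let $S^+$ be the smooth open set obtained by adding to $S^\circ$ the points on the codimension one strata over $\Delta$. Let $k$ and $k^+$ be the inclusions of $S^\circ$ and $S^+$ in $S$. Let $\mathcal K$ be the cone of the natural map
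$$Rk^+_*\Q\otimes f^*\cT\longrightarrow Rk_*T.$$
This map is an isomorphism away from $f^{-1}\Delta$, and is everywhere injective in degree $0$. On $S^+$, its source is concentrated in degree $0$, and the map is bijective in that degree. So $\mathcal K$ has no cohomology sheaves in negative degrees, and its cohomology sheaf in degree $0$ has finite support. A class in $H^1(S,\mathcal K)$ therefore vanishes if it vanishes in every stalk.

By $(*)$, this applies to the image of $\xi$. Thus $\xi|_{S^\circ}$ comes from
$$H^1(S,Rk^+_*\Q\otimes f^*\cT)=H^1(P,\cF\otimes\cG),$$
where $\cF=f_*Rk^+_*\Q$ and $\cG$ is the derived direct image of $\cT$ from $P'$ to $P$. These have depths $2$ and $34$. By Lemmas \ref{barth} and \ref{ambient}, the group is zero.
\end{prf}

We can now prove Theorem \ref{main}.

The smooth cubics with a decomposition of the diagonal form a countable union of closed subsets of $U$ \cite{V1}. So we may replace $Z$ by an irreducible subvariety of dimension $4$, and take $g$ as above. If the theorem fails, every smooth member of $gZ$ has a decomposition of the diagonal, and $\theta$ is algebraic on its intermediate Jacobian \cite{V2}.

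On a very general member, every integral curve in $JX$ spreads out over a generically finite cover of $gZ$. Its class is invariant under a finite index subgroup of the monodromy, hence is a multiple of $\theta$. One of these multiples must be odd. We obtain $Y^\circ\subset Y$ as above, and a smooth projective family of pointed curves $C$ over $Y^\circ$ with maps $C\to JX$ of class $m\theta$, where $m$ is odd. After a further cover, the family has stable reduction at the generic point of every divisor of $Y$.

Let $p:H_1(C,\Z)\to H_\Z$ be the induced map and $p^\dagger$ its adjoint. Both are equivariant for $\pi_1(Y^\circ)$, and $pp^\dagger=m$. In particular $C$ has genus at least $5$. With $w_C$ and $\tau$ as in Lemma \ref{johnson}, put
$$w=\Lambda^2p\circ w_C,\qquad t=\Lambda^3p\circ\tau.$$
By Theorem \ref{vanish}, there is $u\in\Lambda^3H$ with $t(\gamma)\equiv\gamma u-u$ modulo $\theta\wedge H$. For $x\in H$ and $\gamma\in\pi_1(Y^\circ)$, it follows that in $R(H)$
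\begin{equation}\label{flat}
(\gamma w-w)(p^\dagger x)=\iota_xt(\gamma)\equiv\iota_x(\gamma u-u)\pmod{x\wedge H}.
\end{equation}

The pairs $(x,r)$ with $x\in H_\Z$ and $r\equiv\frac12Q(x)$ modulo $R_\Z$ form a subgroup of $H\times R(H)$. Lifting the generators of $\pi_1(C)$ to it gives an area function $w'$ for $p$ with $w'(\alpha)\equiv\frac12Q(p\alpha)$ modulo $R_\Z$. The difference $w-w'$ is linear on $H_1(C)$. Define
$$\ell(x)=\iota_xu-(w-w')(p^\dagger x).$$
We check that $\ell$ satisfies the congruence of Lemma \ref{cube} for every vanishing cycle $\delta$.

By Lemma \ref{generic}(i) and path lifting, $\delta$ is the vanishing cycle along a path in $Y^\circ$ to some divisor $\Sigma$ over $\Delta_1$. Let $\Gamma$ be the group of \S\ref{links} for $\Sigma$, and let $\mu$ be its meridian. Let $z_e$ be the oriented vanishing circles of $C$ there.

By the Picard--Lefschetz formula, the $z_e$ span $(\mu-1)H_1(C,\Q)$. They generate a saturated sublattice, namely the kernel of the map to $H_1$ of the stable curve. Since $(\mu-1)H=\Q\delta$, equivariance gives integers $k_e$ and $n_e$ with
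$$pz_e=k_e\delta,\qquad p^\dagger\delta=\sum n_ez_e,\qquad\sum n_ek_e=m.$$
By (\ref{conj}), the element $\sigma=\sum n_ew(z_e)$ of $R(H)/\delta\wedge H$ depends only on the free homotopy classes of the circles. A finite index subgroup of $\Gamma$ fixes these classes and $\delta$. By (\ref{flat}), it fixes $\sigma-\iota_\delta u$. By (a) and Lemma \ref{mono}(i), $\sigma=\iota_\delta u$. Hence, modulo $R_\Z+\delta\wedge H$,
$$\ell(\delta)\equiv\sum n_ew'(z_e)\equiv\tfrac12\sum n_eQ(k_e\delta)\equiv\tfrac m2Q(\delta)\equiv\tfrac12Q(\delta).$$
The eight vectors $\delta_I$ are vanishing cycles, so this contradicts Lemma \ref{cube}. Finally, stably rational and retract rational varieties have a decomposition of the diagonal. This proves Theorem \ref{main}.

For Corollary \ref{overQ}, take $Z$ linear. The theorem applies to the span of every $5$-tuple of forms outside some hypersurface, and the rational points of that hypersurface satisfy a nonzero integer polynomial $\Phi$. For a rational tuple with $\Phi\ne0$, a very general member of the span is smooth, is not stably rational, and has algebraically independent parameters $t_i$. All members with algebraically independent parameters are conjugate under automorphisms of $\C$, which preserve smoothness and stable rationality. \hfill\rule{1ex}{1.5ex}

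\end{document}
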